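\documentclass[a4paper,10pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{paralist}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{setup}[subsection]{}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\setdefaultenum{\normalfont (a)}{i.}{A.}{1.}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ve}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}

\title{Groups of leaf-preserving diffeomorphisms are perfect in every finite degree of differentiability}
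\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the identity component of the group of compactly supported, leaf-preserving $C^r$-diffeomorphisms of a foliated manifold is perfect for every integer $r\geq 1$. In positive codimension, this was known only if $r$ does not exceed the dimension of the leaves. The proof treats derivatives along and across the leaves by different methods. It also shows that, in a foliation chart, a diffeomorphism at small $C^r$-distance $t$ from the identity is a product of a bounded number of commutators whose entries are at distance $O(\sqrt t)$.
\end{abstract}

\section{Introduction and statement of results}

This article is devoted to commutators of diffeomorphisms which preserve each leaf of a foliation and possess finitely many derivatives. Let $r\geq 1$ be an integer, $M$ a second countable $C^r$-manifold without boundary and $\cF$ a $C^r$-foliation of $M$, with leaves of dimension $n\geq 1$ and codimension $m$. By a \emph{leaf-preserving isotopy} we mean a path $(f_s)_{s\in[0,1]}$ of $C^r$-diffeomorphisms which starts at $\id$, is continuous in the $C^r$-topology, is supported in a fixed compact set, and maps every leaf to itself at all times. The endpoints $f_1$ form a group $\Diff^r_c(M,\cF)_0$. We ask whether this group is \emph{perfect}, i.e., generated by the commutators $[a,b]=aba^{-1}b^{-1}$ of its elements.

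For $m=0$, perfectness is a classical theorem of Thurston \cite{Th} if $r=\infty$, and of Mather \cite{Ma1,Ma2} if $r\neq n+1$ (see \cite{CKK} for a recent account). For $m\geq 1$, the smooth case was settled by Rybicki \cite{Ry} and Tsuboi \cite{Ts}, and the case of homeomorphisms by Fukui and Imanishi \cite{FI}. The method of \cite{Ma2} extends to foliations if $r\leq n$ (cf.\ \cite{LR,Ts}). The results closest to ours are those of Lech and Rybicki \cite{LR} (see also \cite{Le}). They prove perfectness for a larger group, in which at most $s$ of the $r$ derivatives may be transverse to the leaves, provided that $r-s>n+1$. Applied to a $C^r$-diffeomorphism, this produces commutators whose entries have lost $n+2$ transverse derivatives. To our knowledge, the question for $\Diff^r_c(M,\cF)_0$ itself has remained open for all $m\geq1$ and all finite $r\geq n+1$. It is discussed in \cite{LR}, and a negative answer for large $r$ has been considered likely (cf.\ \cite{MR}).

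The difficulty is visible in a foliation chart, where $f(x,y)=(x+u(x,y),y)$ with $x\in\R^n$ and $y\in\R^m$. Mather's two constructions rescale $x$ by a large factor $A$ and then redistribute the diffeomorphism. They multiply the size of $\partial_x^\alpha\partial_y^\beta u$ by $A^{n+1-|\alpha|}$ and $A^{|\alpha|-n-1}$, respectively. If $m\geq 1$, then $|\alpha|$ takes all values from $0$ to $r$ among the derivatives of order $r$, so neither construction is a contraction once $r\geq n+1$. Nevertheless, we have:

\paragraph{Theorem A.} \emph{Let $r\geq 1$ be an integer and $\cF$ be a $C^r$-foliation of $M$ with leaves of positive dimension. Then $\Diff^r_c(M,\cF)_0$ is perfect.}\\[4mm]
Codimension $0$ is allowed, and the proof makes no exception for the value $r=n+1$ studied in \cite{Ma3}. This is unavoidable, since for the product foliation one can restrict diffeomorphisms to a leaf. Our concern, however, is positive codimension. There it does not help to solve the problem on each leaf separately, because the entries of the commutators must be jointly $C^r$ in $(x,y)$.

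Theorem A follows from a quantitative local statement. Let $G$ be the group $\Diff^r_c(M,\cF)_0$ for $M=\R^n\times\R^m$, foliated by the sets $\R^n\times\{y\}$, and let $\mu(f)$ be the $C^r$-norm of $f-\id$. In Section~\ref{sec:local} we prove:

\paragraph{Theorem B.} \emph{There are $N\in\N$ and $C,t_0>0$, depending only on $n$, $m$ and $r$, with the following property. Each $f\in G$ which is supported in $[-1,1]^{n+m}$ and satisfies $\mu(f)\leq t_0$ can be written as}
\[
 f=[a_1,b_1]\cdots[a_N,b_N],
\]
\emph{where $a_i,b_i\in G$ are supported in $[-20,20]^{n+m}$ and $\mu(a_i),\mu(b_i)\leq C\sqrt{\mu(f)}$.}\\[4mm]
The square root is optimal, as $[a,b]$ moves points by at most a constant times $\mu(a)\mu(b)$. For local perfectness of groups of smooth diffeomorphisms, see \cite{HRT}. In Section~\ref{sec:global} we deduce Theorem A and two applications:

\paragraph{Theorem C.} \emph{Let $r\geq 1$ be an integer.}
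\begin{compactenum}
\item \emph{Every element of $G$ is a product of two commutators.}
\item \emph{Let $\pi\colon M\to X$ be a smooth fibre bundle whose base and fibre are closed connected manifolds of positive dimension. Then the identity path component of the group of $C^r$-diffeomorphisms of $M$ which map fibres to fibres is perfect.}
\end{compactenum}

\paragraph{Method and sources.} Our approach is related to the idea, developed by Alzaareer and Schmeding \cite{AS}, of counting derivatives separately in the two factors of a product and of regarding a map on the product as a differentiable family of maps on one factor. We need their exponential law only in an elementary case (Lemma~\ref{lem:mixed}). The derivatives of order $r$ are divided into two kinds. The purely transverse ones are merely continuous in $y$, and they become small when the leaves are shrunk. Each of the others is a leafwise derivative of a family which is $C^1$ in $y$. At a given length scale, such a derivative is therefore determined, up to a small error, by polynomially many leaves.

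In Section~\ref{sec:average} we exploit this fact in a chaining argument. Averaging over random diffeomorphisms makes the derivatives of the second kind small in $L^2$, on all leaves at once. In Section~\ref{sec:trunc} we split off a part whose support is thin in every leaf, leaving a $C^r$-small remainder. This is a leafwise version of the truncation of Sobolev functions due to Liu \cite{Liu} and to Acerbi and Fusco \cite{AF}. In Section~\ref{sec:disperse} the thin part is spread out along the leaves. Here we use our only deep external result, the restricted spectral gap of Boutonnet, Ioana and Salehi Golsefidy \cite{BIS}, which extends work of Bourgain and Yehudayoff \cite{BY}. To be consistent across the leaves, large pieces have to be placed without knowledge of smaller ones. That expansion permits such on-line choices is an idea from the theory of nonblocking networks \cite{FFP}.

These steps reduce the norm modulo commutators. Doing so by cutting, conjugating and reassembling is Mather's idea. In place of his fixed point argument, we use an infinite repetition in the manner of Anderson \cite{An}. Commutators on shrinking balls and roots of flows are used in a related way in the study of distortion \cite{Av,EM}.

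\section{Preliminaries}
\numberwithin{equation}{subsection}

\textbf{Basic notation}: We fix $n,r\geq 1$ and $m\geq 0$, and put $d:=n+m$. Unless a further dependence is indicated, $C$ and $c$ denote positive constants which depend only on $n,m,r$ and may change from line to line. Vectors are measured in the maximum norm, $\langle\cdot,\cdot\rangle$ is the standard inner product, and $\vol$ is Lebesgue measure on $\R^n$. We abbreviate
\[
 W_k:=[-k,k]^n,\qquad T:=[-1,1]^m .
\]
Cubes have sides parallel to the axes. If $Q$ has side length $\ell(Q)$, then $kQ$ is the closed concentric cube of side $k\ell(Q)$. For $k\geq 1$, the inclusion $Q\subseteq Q'$ implies $kQ\subseteq kQ'$.

For $u\colon\R^d\to\R^n$, let $\norm{u}_k:=\max_{|\gamma|\leq k}\sup|\partial^\gamma u|$ and $\norm{u}:=\norm{u}_r$. We write $\id+u$ for the map $(x,y)\mapsto(x+u(x,y),y)$, so that $\mu(\id+u)=\norm{u}$. Let $G_k$ be the group of $C^r$-diffeomorphisms of this form with support in $W_k\times T$. A diffeomorphism $g$ of $\R^n$ is identified with $g\times\id_{\R^m}$. A leaf-preserving $C^{r+1}$-diffeomorphism $g$ of $\R^d$ is called \emph{$B$-bounded} if $\norm{g^{\pm1}-\id}_{r+1}\leq B$.

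\begin{lem}\label{lem:basic}
There is $\delta\in(0,1]$ such that the following holds for all compactly supported $C^r$-maps $u,v,u_1,\dots,u_N\colon\R^d\to\R^n$ and all $|\gamma|\leq r$.
\begin{compactenum}
\item If $\norm{u}\leq\delta$, then $f:=\id+u\in G$, $\mu(f^{-1})\leq2\mu(f)$, $\norm{v\circ f^{\pm1}}\leq 2\norm{v}$ and
\begin{equation}\label{eq:chain}
 |\partial^\gamma(v\circ f)-(\partial^\gamma v)\circ f|\leq C\norm{u}\norm{v}.
\end{equation}
\item If $h_j=\id+u_j$ and $\sum_j\mu(h_j)\leq\delta/2$, then $\mu(h_N\cdots h_1)\leq 2\sum_j\mu(h_j)$.
\item Let $\sum_j\norm{u_j}\leq\delta$ and $\psi_j:=\id+u_1+\dots+u_{j-1}$. Then $\id+\sum_ju_j=h_N\cdots h_1$, where
\[
 h_j:=\psi_{j+1}\psi_j^{-1}=\id+u_j\circ\psi_j^{-1},\qquad \mu(h_j)\leq2\norm{u_j}.
\]
\item Let $\norm{u}\leq\delta$, let $g$ be $B$-bounded and write $g^{-1}(\id+u)g=\id+\tilde u$. Then $\norm{\tilde u}\leq C(B)\norm{u}$. If $B\leq1$, then $|\partial^\gamma\tilde u-(\partial^\gamma u)\circ g|\leq CB\norm{u}$.
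\end{compactenum}
\end{lem}

\begin{proof}
(a) The Chain Rule gives \eqref{eq:chain} whenever $\norm{u}\leq1$. For small $\delta$, the maps $\id+su$ with $s\in[0,1]$ are diffeomorphisms, whence $f\in G$. Moreover, the derivatives of $f^{-1}$ of orders $1,\dots,r$ are bounded by $C$. Since $f^{-1}=\id-u\circ f^{-1}$, we get $\mu(f^{-1})\leq C\mu(f)$. After decreasing $\delta$, the remaining assertions follow from \eqref{eq:chain} for $f$ and $f^{-1}$.

(b) For $F_j:=h_j\cdots h_1$ we have $F_j-\id=\sum_{i\leq j}u_i\circ F_{i-1}$. Now use (a) and induction.

(c) This is immediate from (a).

(d) If $g^{-1}=\id+\xi$, then
\[
 \tilde u=\Big(u+\int_0^1\big(D_x\xi\circ(\id+su)\big)\,u\;ds\Big)\circ g .
\]
The integral has $C^r$-norm at most $CB\norm{u}$, and the Chain Rule yields both estimates.
\end{proof}

\begin{setup}\label{setup:gamma}
Let $\Gamma$ be the set of multi-indices of length $r$ which involve at least one derivative with respect to $x$. We define
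\[
 \nu(u):=\max_{\gamma\in\Gamma}\,\sup_{y\in\R^m}\norm{\partial^\gamma u(\bullet,y)}_{L^2(\R^n)},\qquad \nu(\id+u):=\nu(u).
\]
Conjugation by $x\mapsto x/A$, where $A\geq1$, turns $\id+u$ into $\id+u_A$ with $u_A(x,y):=A^{-1}u(Ax,y)$. We have
\begin{equation}\label{eq:scale}
 \norm{u_A}\leq A^{r-1}\norm{u},\qquad \nu(u_A)\leq A^{r-1}\nu(u),\qquad |\partial_y^\beta u_A|\leq A^{-1}\norm{u}\quad(|\beta|\leq r).
\end{equation}
Fix a smooth probability density $\phi$ on $\R^n$ with support in $W_1$. For $0<\ell\leq1$, let $S_\ell$ denote convolution with $\phi_\ell:=\ell^{-n}\phi(\bullet/\ell)$ in the variable $x$ alone.
\end{setup}

\begin{lem}\label{lem:mixed}
Let $u$ be a $C^r$-map with support in $W_3\times T$ and $\norm{u}\leq1$. Let $\gamma\in\Gamma$. Then $v:=S_\ell\partial^\gamma u$ is supported in $W_4\times T$ and satisfies
\[
 |v|\leq1,\qquad |v|\leq C\ell^{-1}\norm{u}_0^{1/r},\qquad |v(x,y)-v(x,y')|\leq C\ell^{-1}|y-y'| .
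\]
\end{lem}

\begin{proof}
The support condition and the first bound are clear. Write $\partial^\gamma=\partial_{x_i}\partial^{\gamma'}$. Then $v(\bullet,y)=(\partial_{x_i}\phi_\ell)*\partial^{\gamma'}u(\bullet,y)$, and $\norm{\partial_{x_i}\phi_\ell}_{L^1}\leq C/\ell$. The second bound follows from the interpolation inequality $\norm{u}_{r-1}\leq C\norm{u}_0^{1/r}\norm{u}_r^{1-1/r}$. Finally, $(y,x)\mapsto\partial^{\gamma'}u(x,y)$ is a $C^{1,0}$-map in the sense of \cite{AS}, i.e., it is continuous together with its first derivatives in $y$. Hence $y\mapsto\partial^{\gamma'}u(\bullet,y)$ is a $C^1$-map into $C(W_3,\R^n)$ \cite[Theorem A]{AS}. Its partial derivatives have norm at most $1$, which gives the third bound.
\end{proof}

We shall modify diffeomorphisms by operations which do not change their class in the abelianization, and we have to keep track of the cost.

\begin{defn}\label{defn:move}
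A \emph{$(B,t)$-move} replaces a product $h_+hh_-$ with $h_+(ghg^{-1})h_-$. Here $h,h_\pm\in G_6$ satisfy $\mu(h),\mu(h_\pm)\leq Bt$, and $g$ is a $B$-bounded diffeomorphism of $\R^n$ with support in $W_6$.

Let $P(t)$ and $P'(t)$ be properties of diffeomorphisms. We say that every $f$ with $P(t)$ \emph{can be moved} to some $f'$ with $P'(t)$ if there are $B\in\N$ and $t_0>0$ such that, for all $t\in(0,t_0]$, each $f$ with $P(t)$ is transformed into some $f'$ with $P'(t)$ by at most $B$ successive $(B,t)$-moves. The numbers $B$ and $t_0$ may depend on all constants chosen beforehand, but not on $t$ or $f$. In proofs of such statements, $t$ is always taken sufficiently small.
\end{defn}

\begin{rem}
Statements of this kind can be concatenated, and $t$ can be replaced with a constant multiple. By Lemma~\ref{lem:basic}\,(b) and (d), they can also be applied to the factors of a product of boundedly many elements of $G_6$ of size $O(t)$, one factor at a time. In particular, we may conjugate each factor of such a product by its own $g$ as in Definition~\ref{defn:move}.

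Let $k<6$. An affine map $x\mapsto sx+e$ with $s>0$ which takes $W_k$ into the interior of $W_6$ agrees on $W_k$ with a smooth diffeomorphism supported in $W_6$. Thus we may also conjugate elements of $G_k$ by a fixed map of this form.
\end{rem}

\section{Averaging on all leaves at once}\label{sec:average}

We first remove the low frequencies, for which translations suffice.

\begin{prop}\label{prop:low}
For each $\eta>0$ there is $K\geq1$ such that the following holds for each $\rho>0$. Every $f\in G_1$ with $\mu(f)\leq t$ can be moved to a product $f'f''$ with $f',f''\in G_2$ and
\[
 \mu(f')\leq\eta t,\qquad\mu(f'')\leq Kt,\qquad\norm{f''-\id}_0\leq\rho t .
\]
\end{prop}

\begin{proof}
Write $f=\id+u$ and move $f$ to $\id+u_A$. The map $\bar u:=S_1u_A$ is supported in $W_2\times T$. Letting all $x$-derivatives fall on $\phi$, we obtain $\norm{\bar u}\leq Ct/A$ from \eqref{eq:scale}. Fix $A\geq 1$, depending on $\eta$, such that $\norm{\bar u}\leq\eta t/2$.

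Given $\rho$, choose $e_1,\dots,e_N\in W_1$ such that
\[
 \Big|\frac1N\sum_{j=1}^N\zeta(e_j)-\int\zeta\phi\,dx\Big|\leq\frac{\rho}{2A^{r}}\norm{\zeta}_1
\]
for all $C^1$-functions $\zeta$ on $\R^n$. This is possible by the Arzel\`a--Ascoli Theorem, since $\phi\,dx$ is a weak limit of averages of point masses. Apply Lemma~\ref{lem:basic}\,(c) with $N$ summands equal to $u_A/N$, and conjugate the $j$th factor by the translation by $e_j$. The resulting product $\id+w\in G_2$ satisfies $\norm{w}\leq4A^{r-1}t$. The maps $\psi_j$ and all partial products move points by at most $4A^{r-1}t$. Hence the formula in the proof of Lemma~\ref{lem:basic}\,(b) gives
\[
 \Big|w(x,y)-\frac1N\sum_{j=1}^Nu_A(x-e_j,y)\Big|\leq CA^{2r}t^2 .
\]
Thus $\norm{w-\bar u}_0\leq\rho t$ for small $t$. Put $f'':=\id+w-\bar u$ and $f':=\id+\bar u\circ(f'')^{-1}$. Then $f'f''=\id+w$, and the assertion holds with $K:=4A^{r-1}+\eta$.
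\end{proof}

The next lemma provides a single diffeomorphism of $\R^n$ which decorrelates two given functions on every leaf. We use McDiarmid's inequality \cite{McD}: if $X$ is a function of finitely many independent random variables, and changing the $k$th variable changes $X$ by at most $c_k$, then
\[
 \mathbb P(|X-\mathbb EX|\geq s)\leq2\exp\Big(-2s^2\Big/\sum_kc_k^2\Big).
\]

\begin{lem}[Decorrelation]\label{lem:decor}
For each $\kappa\in(0,1]$ there is $\rho>0$ with the following property. Let $p,q\colon\R^d\to\R^n$ be $C^r$-maps with support in $W_3\times T$ such that $\norm{p},\norm{q}\leq1$ and $\norm{p}_0\leq\rho$. Then there is a $\kappa$-bounded diffeomorphism $g$ of $\R^n$, supported in $W_6$, such that
\begin{equation}\label{eq:decor}
 \Big|\int_{\R^n}\big\langle(\partial^\gamma q)(x,y),(\partial^\gamma p)(g(x),y)\big\rangle\,dx\Big|\leq\kappa\qquad\text{for all }y\in\R^m,\ \gamma\in\Gamma .
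\end{equation}
\end{lem}

\begin{proof}
\textit{Step 1. A random diffeomorphism.} Fix a smooth function $\chi$ on $\R^n$ with support in $W_2$ and $\chi=1$ on $W_1$. Put $s_j:=2^{-(r+2)j}$ and $\ell_j:=s_j^{n+2}$. For an integer $J\geq1$ to be chosen, let
\[
 g(x):=x+\sum_{j\geq J}s_j\sum_{k\in\Z^n,\ 2^{-j}k\in W_4}\chi(2^jx-k)\,\theta_{j,k},
\]
where the $\theta_{j,k}\in W_1$ are independent random vectors with density $\phi$. For every outcome, $g-\id$ is supported in $W_5$ and $\norm{g-\id}_{r+1}\leq C2^{-J}$. The same holds if a summand is omitted. For large $J$, the map $g$ is therefore a $\kappa$-bounded diffeomorphism.

Fix $\gamma\in\Gamma$ and set
\[
 X_j(y):=\int\big\langle(S_{\ell_j}\partial^\gamma q)(x,y),(S_{\ell_j}\partial^\gamma p)(g(x),y)\big\rangle\,dx .
\]
As $j\to\infty$, this converges to the integral in \eqref{eq:decor}. It vanishes if $y\notin T$.

\textit{Step 2. One scale and one leaf.} Fix $j\geq J$ and $y\in T$. We condition on all $\theta_{i,k}$ with $i\neq j$ and write $\mathbb E'$ for the expectation over the remaining variables.

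Given $x_0\in W_4$, there is an index $k$ such that $\chi(2^jx-k)=1$ for $x$ near $x_0$. For such $x$ we have $g(x)=\tilde g(x)+s_j\theta_{j,k}$, where $\tilde g$ is $C$-Lipschitz and independent of $\theta_{j,k}$. So $g(x)$ has the continuous conditional density
\[
 \omega(x,x')=\mathbb E'\,\phi_{s_j}(x'-\tilde g(x)).
\]
It follows that $\omega$ is locally Lipschitz on $W_4\times\R^n$ with constant $Cs_j^{-n-1}$. By convexity, it is Lipschitz with the same constant. For $i\in\{j,j+1\}$,
\[
 \mathbb E'X_i(y)=\iint\big\langle(S_{\ell_i}\partial^\gamma q)(x,y),(S_{\ell_i}\partial^\gamma p)(x',y)\big\rangle\,\omega(x,x')\,dx\,dx' .
\]
Transferring both convolutions to $\omega$, we see that this differs from the same integral without $S_{\ell_i}$ by at most $C\ell_js_j^{-n-1}=Cs_j$. Thus $\Delta_j(y):=X_{j+1}(y)-X_j(y)$ satisfies $|\mathbb E'\Delta_j(y)|\leq Cs_j$.

There are at most $C2^{jn}$ variables $\theta_{j,k}$. Changing one of them changes $g$ only on a cube of side $4\cdot2^{-j}$, and so changes $\Delta_j(y)$ by at most $C2^{-jn}$. We apply McDiarmid's inequality with $s=2^{-j/4}$ and then integrate over the variables which were held fixed. Since $n\geq 1$, this gives
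\begin{equation}\label{eq:tail}
 \mathbb P\big(|\Delta_j(y)|>C2^{-j/4}\big)\leq2\exp(-c\,2^{j/2}).
\end{equation}

\textit{Step 3. All scales and all leaves.} By Lemma~\ref{lem:mixed}, $\Delta_j$ is Lipschitz in $y$ with constant $C/\ell_{j+1}$, for every outcome. Choose a $2^{-j}\ell_{j+1}$-dense subset of $T$ with at most $2^{Cj}$ points, and apply \eqref{eq:tail} at each of them. The series $\sum_j2^{Cj}\exp(-c\,2^{j/2})$ converges. So if $J$ is large, independently of $p$ and $q$, there is an outcome for which
\[
 |\Delta_j(y)|\leq C2^{-j/4}\qquad\text{for all }j\geq J,\ y\in T,\ \gamma\in\Gamma .
\]
Lemma~\ref{lem:mixed} also gives $|X_J(y)|\leq C\ell_J^{-1}\rho^{1/r}$. Hence the left-hand side of \eqref{eq:decor} is at most $C2^{-J/4}+C\ell_J^{-1}\rho^{1/r}$. It remains to choose first $J$ and then $\rho$.
\end{proof}

\begin{prop}\label{prop:high}
There is $C_1\geq1$, depending only on $n,m,r$, such that for each $\ve>0$ there is $\rho>0$ with the following property. Every $f\in G_2$ with $\mu(f)\leq t$ and $\norm{f-\id}_0\leq\rho t$ can be moved to some $F\in G_3$ with $\mu(F)\leq C_1t$ and $\nu(F)\leq\ve t$.
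\end{prop}

\begin{proof}
Let $\kappa\in(0,1]$ and $N\in\N$, and take $\rho$ from Lemma~\ref{lem:decor}. Lemma~\ref{lem:basic}\,(c), with $N$ equal summands, gives $f=h_N\cdots h_1$ with
\[
 h_j=\id+p_j\in G_2,\qquad\norm{p_j}\leq2t/N,\qquad\norm{p_j}_0\leq\rho t/N .
\]
We shall choose $\kappa$-bounded diffeomorphisms $g_1,\dots,g_N$ of $\R^n$ one after the other. Put
\[
 g_j^{-1}h_jg_j=\id+v_j,\qquad F_j:=(\id+v_j)\cdots(\id+v_1)=\id+w_j,
\]
with $F_0=\id$. Whatever the choices, these maps lie in $G_3$, and $\norm{v_j}\leq Ct/N$ and $\norm{w_j}\leq C_1t$ by Lemma~\ref{lem:basic}. The constants do not depend on $\kappa$ or $N$.

Once $g_1,\dots,g_{j-1}$ are chosen, set $q_j:=w_{j-1}\circ F_{j-1}^{-1}$. Let $g_j$ be given by Lemma~\ref{lem:decor} for $p=Np_j/(2t)$ and $q=q_j/(2C_1t)$.

Fix $\gamma\in\Gamma$ and $y\in\R^m$, and let $E_j:=\norm{\partial^\gamma w_j(\bullet,y)}_{L^2}^2$. We have $w_j=w_{j-1}+v_j\circ F_{j-1}$, and Lemma~\ref{lem:basic}\,(a) and (d) give
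\begin{align*}
 |\partial^\gamma w_{j-1}-(\partial^\gamma q_j)\circ F_{j-1}|&\leq Ct^2,\\
 |\partial^\gamma(v_j\circ F_{j-1})-(\partial^\gamma p_j)\circ g_j\circ F_{j-1}|&\leq C(\kappa+t)t/N .
\end{align*}
All these functions are supported in $W_3\times T$. The map $F_{j-1}$ preserves the leaf $\R^n\times\{y\}$, and its Jacobian there differs from $1$ by at most $Ct$. Expanding the square and changing variables, we find that
\[
 E_j-E_{j-1}\leq2\int\big\langle(\partial^\gamma q_j)(x,y),(\partial^\gamma p_j)(g_j(x),y)\big\rangle\,dx+C\Big(\kappa+t+\frac1N\Big)\frac{t^2}N .
\]
By the choice of $g_j$, the integral is at most $C\kappa t^2/N$. Summation yields $E_N\leq C(\kappa+t+1/N)t^2$. Thus $F:=F_N$ is as required if $\kappa$, $1/N$ and $t$ are small in terms of $\ve$.
\end{proof}

\section{Truncation along the leaves}\label{sec:trunc}

The usual truncation of Sobolev functions uses the maximal function on $\R^d$, whose exceptional set need not be thin in every leaf. We show that the maximal function along the leaves suffices if the purely transverse derivatives are uniformly small. In this section, \emph{dyadic cubes} are the closed cubes $2^{-j}(k+[0,1]^d)$ with $j\in\Z$ and $k\in\Z^d$.

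\begin{lem}[Truncation]\label{lem:trunc}
There is $\ve_1>0$ such that the following holds for $0<\ve\leq\ve_1$ and $\lambda>0$. Let $w\colon\R^d\to\R^n$ be a $C^r$-map with support in $W_1\times T$ such that $\nu(w)\leq\ve\lambda$ and $|\partial_y^\beta w|\leq\lambda$ for $|\beta|=r$. Then there are a finite set $\cQ$ of dyadic cubes of side at most $1$ and a decomposition $w=w_0+\sum_{Q\in\cQ}b_Q$ into $C^r$-maps such that:
\begin{compactenum}
\item $w_0$ is supported in $W_2\times T$, and $\norm{w_0}\leq C\lambda$.
\item $b_Q$ is supported in $2Q$, $\norm{b_Q}\leq C\norm{w}$ and $\norm{b_Q}_0\leq C\ell(Q)\norm{w}$.
\item The union of the cubes $3Q$ lies in $W_2\times T$ and meets each leaf in a set of volume at most $C\ve$.
\item If $Q,Q'\in\cQ$ and $3Q$ meets $3Q'$, then $\ell(Q')\leq2\ell(Q)$.
\end{compactenum}
\end{lem}

\begin{proof}
\textit{Step 1. The exceptional set.} Let $H:=\max_{|\gamma|=r}|\partial^\gamma w|$. Let $H^*(x,y)$ be the supremum of the means of $H(\bullet,y)$ over the cubes in $\R^n$ with centre $x$. Then $H\leq H^*$, and $\Omega:=\{H^*>2\lambda\}$ is open in $\R^d$.

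We have $H\leq\lambda+H'$, where $H':=\sum_{\gamma\in\Gamma}|\partial^\gamma w|$ satisfies $\int H'(x,y)\,dx\leq C\ve\lambda$ for all $y$. By the Hardy--Littlewood inequality \cite[Chapter I]{St}, $\Omega$ meets each leaf in a set of volume at most $C\ve$. A cube with centre outside $W_2$ which meets $W_1$ has side at least $2$. Hence $\Omega\subseteq W_2\times T$ if $\ve_1$ is small.

Let $z_0=(x_0,y_0)\notin\Omega$, and let $P_{z_0}$ be the Taylor polynomial of $w$ at $z_0$ of order $r-1$. Expand $w(x,\bullet)$ at $y_0$ to order $r-1$, and then expand each coefficient $\partial_y^\beta w(\bullet,y_0)$ at $x_0$ to order $r-1-|\beta|$. For $z=(x,y)$ with $|z-z_0|\leq R$, this gives
\[
 |w(z)-P_{z_0}(z)|\leq CR^r\Big(\lambda+\int_0^1H(x_0+s(x-x_0),y_0)\,ds\Big).
\]
For each $s$, the mean of the integrand over $|x-x_0|\leq R$ is at most $H^*(z_0)\leq2\lambda$. Therefore
\begin{equation}\label{eq:mean}
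 R^{-d}\int_{|z-z_0|\leq R}|w-P_{z_0}|\,dz\leq C\lambda R^r\qquad\text{for all }z_0\notin\Omega,\ R>0 .
\end{equation}

\textit{Step 2. Whitney cubes.} Let $\mathcal W$ be the set of maximal dyadic cubes $Q$ with $\dist(Q,\R^d\setminus\Omega)\geq10\ell(Q)$. They cover $\Omega$ and have side at most $1$. By maximality, there is $z_Q\notin\Omega$ with $\dist(z_Q,Q)\leq21\ell(Q)$. Thus
\[
 9\ell(Q)\leq\dist(z,\R^d\setminus\Omega)\leq|z-z_Q|\leq23\ell(Q)\qquad\text{for }z\in3Q .
\]
As $23/9<4$, properties (c) and (d) hold for all of $\mathcal W$. In particular, the cubes $3Q$ have bounded overlap and form a locally finite cover of $\Omega$. As in \cite[Chapter VI]{St}, take a smooth partition of unity $(\chi_Q)_{Q\in\mathcal W}$ on $\Omega$, with $\chi_Q$ supported in $2Q$ and $|\partial^\gamma\chi_Q|\leq C\ell(Q)^{-|\gamma|}$ for $|\gamma|\leq r$.

Put $P_Q:=P_{z_Q}$ and $b_Q:=\chi_Q(w-P_Q)$. Let $H_Q$ be the maximum of $H$ on $\{|z-z_Q|\leq23\ell(Q)\}$. By Taylor's Theorem,
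\begin{equation}\label{eq:bQ}
 |\partial^\gamma b_Q|\leq C\ell(Q)^{r-|\gamma|}H_Q\qquad(|\gamma|\leq r),
\end{equation}
which implies (b). Since $H(z_Q)\leq2\lambda$, the function $H$ is uniformly continuous and $\Omega$ is bounded, the set $\cQ:=\{Q\in\mathcal W\colon H_Q>3\lambda\}$ is finite. So $w_0:=w-\sum_{Q\in\cQ}b_Q$ is $C^r$ and supported in $W_2\times T$.

\textit{Step 3. The remainder.} Because the support is bounded, it suffices to estimate the derivatives of $w_0$ of order $r$. Near a point outside $\Omega$ we have $w_0=w$, and at this point $H\leq2\lambda$. On $\Omega$,
\[
 w_0=\sum_{Q\in\mathcal W}\chi_QP_Q+\sum_{Q\in\mathcal W\setminus\cQ}b_Q .
\]
By \eqref{eq:bQ}, the second sum contributes at most $C\lambda$. If $z\in2Q\cap2Q'$, then $3Q\cap3Q'$ contains the cube with centre $z$ and side $\ell(Q)/2$. By \eqref{eq:mean}, the mean of $|P_Q-P_{Q'}|$ over this cube is at most $C\lambda\ell(Q)^r$. All norms on the polynomials of degree less than $r$ are equivalent, so rescaling gives
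\[
 |\partial^\gamma(P_Q-P_{Q'})(z)|\leq C\lambda\ell(Q)^{r-|\gamma|}\qquad(|\gamma|\leq r).
\]
Write the first sum as $P_Q+\sum_{Q'}\chi_{Q'}(P_{Q'}-P_Q)$. By the Leibniz Rule, its derivatives of order $r$ at $z$ are bounded by $C\lambda$. This proves (a).
\end{proof}

\section{Dispersing diffeomorphisms with thin support}\label{sec:disperse}

The group $\SL_{n+1}(\R)$ acts on real projective $n$-space, in which $\R^n$ is an affine chart of full measure. The quasi-regular representation is thus realized on $L^2(\R^n)$ by $\pi(g)F=|\det Dg^{-1}|^{1/2}\,F\circ g^{-1}$. The following result is \cite[Corollary C]{BIS}, applied to the dense subgroup $\SL_{n+1}(\mathbb Q)$ and to the whole projective space.

\begin{thm}[Boutonnet, Ioana and Salehi Golsefidy]\label{thm:BIS}
For each identity neighbourhood $U\subseteq\SL_{n+1}(\R)$, there are a finite set $\Sigma\subseteq U$ and a finite-dimensional subspace $V\subseteq L^2(\R^n)$ such that the operator
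\[
 P:=\frac1{2|\Sigma|}\sum_{g\in\Sigma}\big(\pi(g)+\pi(g^{-1})\big)
\]
satisfies $\norm{PF}_{L^2}\leq\frac12\norm{F}_{L^2}$ for all $F\perp V$.
\end{thm}

\begin{lem}\label{lem:expand}
For each $\theta>0$, there are $\ve_0>0$ and $1$-bounded diffeomorphisms $g_1,\dots,g_N$ of $\R^n$, supported in $W_6$, such that all $g_i^{\pm1}$ are $2$-Lipschitz and
\begin{equation}\label{eq:expand}
 \sum_{i=1}^N\vol(g_i(E)\cap E')\leq\theta N\sqrt{\vol(E)\vol(E')}
\end{equation}
for all measurable $E\subseteq W_5$ and $E'\subseteq W_6$ with $\min\{\vol(E),\vol(E')\}\leq\ve_0$.
\end{lem}

\begin{proof}
Choose $k\in\N$ with $2^{2-k}\leq\theta$, and a smooth function $\zeta$ with support in $W_6$ and $\zeta=1$ on $W_5$. Let $U$ be a symmetric identity neighbourhood which is so small that the following holds for each $g\in U^k$. The map $\hat g:=\id+\zeta\cdot(g-\id)$ is a well-defined $1$-bounded diffeomorphism, $\hat g^{\pm1}$ is $2$-Lipschitz, and $|\det Dg|\leq4$ on $W_5$.

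Take $P$ as in Theorem~\ref{thm:BIS}. Then $P^k$ is self-adjoint, and it is the mean of $\pi(g)$ over a list of $N$ elements $g\in U^k$. Let $g_1,\dots,g_N$ be the corresponding maps $\hat g$. The left-hand side of \eqref{eq:expand} is at most $2N\langle P^k1_E,1_{E'}\rangle$.

Since $P$ is the sum of an operator of norm at most $\frac12$ and an operator of finite rank, $P^k$ is the sum of an operator of norm at most $2^{-k}$ and an operator of finite rank. For fixed $F\in L^2$ we have $|\langle1_E,F\rangle|\leq\norm{1_E}_{L^2}\norm{1_EF}_{L^2}$, and the last factor tends to $0$ with $\vol(E)$. Hence there is $\ve_0>0$ such that $\norm{P^k1_E}_{L^2}\leq2^{1-k}\norm{1_E}_{L^2}$ for every set $E\subseteq\R^n$ of volume at most $\ve_0$. Apply this to the smaller of $E$ and $E'$.
\end{proof}

A \emph{grid} in $\R^n$ is the family of half-open cubes $e+3\cdot2^{-j}(k+[0,1)^n)$, where $e\in\R^n$ is fixed, $j\in\Z$ and $k\in\Z^n$. We call $j$ the \emph{generation} of the cube. Its \emph{parent} is the cube of generation $j-1$ containing it. Grids in $\R^d$ are defined likewise. In the next lemma, property (b) is what will make the choices on different leaves compatible.

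\begin{lem}[On-line packing]\label{lem:pack}
For each $a\in(0,1)$, there are $\ve>0$ and $g_1,\dots,g_N$ as in Lemma~\ref{lem:expand} such that the following holds for every grid in $\R^n$. To each finite set $\cI$ of grid cubes in $W_2$ with $\vol(\bigcup\cI)\leq\ve$, and each $I\in\cI$, one can assign a set $S(I,\cI)\subseteq\{1,\dots,N\}$ such that:
\begin{compactenum}
\item $S(I,\cI)$ has at least $N/2$ elements.
\item $S(I,\cI)$ depends only on $I$ and on the members of $\cI$ of side at least $\ell(I)$.
\item For each $x\in\R^n$, there are at most $2aN$ indices $i$ for which some $I\in\cI$ satisfies $i\in S(I,\cI)$ and $x\in g_i(9I)$.
\end{compactenum}
\end{lem}

\begin{proof}
Choose $\theta\in(0,a]$ with $2^n4^{n+2}49^n\theta^2\leq\frac12$, and take $g_1,\dots,g_N$ and $\ve_0$ from Lemma~\ref{lem:expand}. Choose $\ve>0$ with $2\ve\leq\min\{100^{-n},49^{-n}\ve_0\}$.

\textit{Step 1. Blocked cubes.} Call $Z\subseteq W_4$ \emph{small} if it is a finite union of grid cubes and $\vol(Z)\leq2\ve$. The grid cubes $R$ contained in a small set $Z$ have side at most $1/100$. Let $Z^*\subseteq W_5$ be the union of the corresponding cubes $49R$. Considering maximal cubes, we get $\vol(Z^*)\leq49^n\vol(Z)\leq\ve_0$. Put
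\[
 V(Z):=\{x\in\R^n\colon x\in g_i(Z^*)\text{ for more than }aN\text{ indices }i\}.
\]
By \eqref{eq:expand}, $a\vol(V(Z))\leq\theta\sqrt{\vol(Z^*)\vol(V(Z))}$, whence $\vol(V(Z))\leq\vol(Z^*)$.

Call a grid cube $R\subseteq W_3$ \emph{$Z$-blocked} if $g_i(R)\subseteq V(Z)$ for more than $N/4$ indices $i$. If $E$ is the union of these cubes, then
\[
 \frac N4\vol(E)\leq\sum_i\vol\big(E\cap g_i^{-1}(V(Z))\big)\leq2^n\theta N\sqrt{\vol(E)\vol(V(Z))}.
\]
So $\vol(E)\leq4^{n+2}49^n\theta^2\vol(Z)$. The union of the parents of all $Z$-blocked cubes therefore has volume at most $2^n\vol(E)\leq\frac12\vol(Z)\leq\ve$. In particular, it lies in $W_4$.

\textit{Step 2. Reserving space.} For $j\in\Z$ and small $Z$, let $\Phi_j(Z)$ be the union of the cubes in $\cI$ of generation at most $j$ and of the parents of the $Z$-blocked cubes of generation at most $j$. By Step 1, $\Phi_j(Z)$ is small. It is a union of cubes of generation $j$, and it increases with $Z$ and with $j$. Hence the sequence $\emptyset,\Phi_j(\emptyset),\Phi_j(\Phi_j(\emptyset)),\dots$ increases and becomes stationary at a small set $Z_j=\Phi_j(Z_j)$.

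We have $Z_j\subseteq Z_{j+1}$, and $Z_j$ is empty for $j\leq0$. The set $Z_j$ depends only on the cubes in $\cI$ of generation at most $j$. By construction,
\begin{equation}\label{eq:closed}
 \text{a cube of generation $\leq j$ whose parent is not contained in $Z_j$ is not $Z_j$-blocked.}
\end{equation}

\textit{Step 3. The assignment.} For $I\in\cI$, let $j=j(I)$ be minimal with $I\subseteq Z_j$. It is at most the generation of $I$. Let $R(I)$ be the largest grid cube with $I\subseteq R(I)\subseteq Z_j$; its generation is at most $j$. Let $R'(I)$ be the cube of generation $j-1$ which contains $I$. Both cubes have side at most $1/50$ and thus lie in $W_3$.

By \eqref{eq:closed} and maximality, $R(I)$ is not $Z_j$-blocked. Since $I\not\subseteq Z_{j-1}$, the cube $R'(I)$ is not $Z_{j-1}$-blocked. Therefore
\[
 S(I,\cI):=\{i\colon g_i(R(I))\not\subseteq V(Z_j)\text{ and }g_i(R'(I))\not\subseteq V(Z_{j-1})\}
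\]
satisfies (a). It satisfies (b) by Step 2.

\textit{Step 4. Proof of} (c). As the maps $g_i^{\pm1}$ are $2$-Lipschitz, for cubes with $\ell(R_0)\leq\ell(R)$ we have
\begin{equation}\label{eq:swallow}
 g_{i_0}(9R_0)\cap g_i(9R)\neq\emptyset\quad\Longrightarrow\quad g_{i_0}(R_0)\subseteq g_i(49R).
\end{equation}
Indeed, each point of $g_i^{-1}g_{i_0}(R_0)$ is then within $20\ell(R_0)$ of $9R$.

Fix $x$ and consider the pairs $(I,i)$ with $i\in S(I,\cI)$ and $x\in g_i(9I)$; we may assume that there are some. Let $j$ be the largest value of $j(I)$ which occurs. Among the pairs with $j(I)=j$, choose $(I_0,i_0)$ such that $\ell(R(I_0))$ is minimal. Pick
\[
 x'\in g_{i_0}(R(I_0))\setminus V(Z_j),\qquad x''\in g_{i_0}(R'(I_0))\setminus V(Z_{j-1}).
\]
If $(I,i)$ is a pair with $j(I)=j$, then $x'\in g_i(49R(I))\subseteq g_i(Z_j^*)$ by \eqref{eq:swallow}. This holds for at most $aN$ indices $i$. If $j(I)<j$, then $R(I)\subseteq Z_{j-1}$ and $\ell(R(I))\geq\ell(R'(I_0))$. Now \eqref{eq:swallow} gives $x''\in g_i(Z_{j-1}^*)$, which again holds for at most $aN$ indices.
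\end{proof}

\begin{prop}\label{prop:disperse}
For each $\eta>0$ there is $\ve>0$ with the following property. Consider diffeomorphisms $h\in G_2$ with $\mu(h)\leq t$ which are supported in the union of the interiors of finitely many disjoint cubes of some grid in $\R^d$. Assume that these cubes lie in $W_2\times T$ and that their union meets each leaf in a set of volume at most $\ve$. Then every such $h$ can be moved to some $h'\in G_3$ with $\mu(h')\leq\eta t$.
\end{prop}

\begin{proof}
Let $a\in(0,1)$, and take $\ve$ and $g_1,\dots,g_N$ from Lemma~\ref{lem:pack}. Write the given cubes as $Q=I_Q\times J_Q\subseteq\R^n\times\R^m$. For each $y$, the family $\cI_y:=\{I_Q\colon y\in J_Q\}$ consists of disjoint cubes of total volume at most $\ve$. Define
\[
 S_Q:=S(I_Q,\cI_y)\qquad\text{for }y\in J_Q .
\]
If $\ell(Q')\geq\ell(Q)$, then $J_{Q'}$ contains $J_Q$ or is disjoint from it. By Lemma~\ref{lem:pack}\,(b), the set $S_Q$ is therefore independent of $y\in J_Q$.

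Consider all pairs $(Q,i)$ with $i\in S_Q$. Fix one of them, $(Q_0,i_0)$, and a point $(x_0,y_0)\in g_{i_0}(Q_0)$. Let $(Q,i)$ be a pair such that $\ell(Q)\geq\ell(Q_0)$ and $g_i(Q)$ meets $g_{i_0}(Q_0)$. Then $I_Q\in\cI_{y_0}$, and $g_i^{-1}(x_0)$ is within $4\ell(Q_0)$ of $I_Q$. In particular, $x_0\in g_i(9I_Q)$, which leaves at most $2aN$ possibilities for $i$. For each $i$ there are at most $10^n$ possibilities for $Q$, because the $I_Q$ are disjoint grid cubes of side at least $\ell(Q_0)$.

Proceeding greedily from large to small cubes, we can thus colour the pairs with at most $2\cdot10^naN$ colours in such a way that the sets $g_i(Q)$ of any one colour are disjoint. Order the colours, and order the pairs (colour, index) lexicographically.

The map $h$ is the product of commuting maps $h_Q$ supported in the interiors of the cubes $Q$. By Lemma~\ref{lem:basic}\,(c), $h_Q$ is a product of $|S_Q|$ factors with support in the interior of $Q$ and norm at most $4t/N$. Label them $h_{Q,i}$ for $i\in S_Q$, so that they appear in the order of (colour of $(Q,i)$, $i$). For a colour $k$, let $h_{k,i}$ be the product of those $h_{Q,i}$ for which $(Q,i)$ has colour $k$. Then $\mu(h_{k,i})\leq4t/N$ and
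\[
 h=\prod_k\prod_ih_{k,i}.
\]
The number of factors is bounded in terms of $a$, so $h$ can be moved to
\[
 h':=\prod_k\Big(\prod_ig_ih_{k,i}g_i^{-1}\Big)\in G_3 .
\]
Within each bracket, the factors have disjoint supports. As the $g_i$ are $1$-bounded, each bracket has norm at most $Ct/N$, with $C$ independent of $a$. Lemma~\ref{lem:basic}\,(b) now gives $\mu(h')\leq Cat$, and it suffices to take $a$ small.
\end{proof}

\begin{prop}\label{prop:L2}
For each $\eta>0$ there is $\ve>0$ such that every $F\in G_3$ with $\mu(F)\leq t$ and $\nu(F)\leq\ve t$ can be moved to some $F'\in G_3$ with $\mu(F')\leq\eta t$.
\end{prop}

\begin{proof}
Let $A\geq3$. Write $F=\id+u$ and move $F$ to $\id+w$, where $w:=u_A$. By \eqref{eq:scale}, Lemma~\ref{lem:trunc} applies with $\lambda=t/A$ and with $A^r\ve$ in place of $\ve$, provided that $A^r\ve\leq\ve_1$. We obtain $w=w_0+\sum_{Q\in\cQ}b_Q$.

We sort the cubes by the familiar one-third trick. For $Q\in\cQ$, write $3Q=2^{-j}(k+[0,3]^d)$ with $j\geq0$ and $k\in\Z^d$. Divide $\cQ$ into $s:=2\cdot3^d$ classes $\cQ_1,\dots,\cQ_s$, according to the residues $j_0\in\{0,1\}$ of $j$ modulo $2$ and $k_0\in\{0,1,2\}^d$ of $k$ modulo $3$. Since $2^{j-j_0}\equiv1$ modulo $3$, we have $2^{-j}k\in2^{-j_0}k_0+3\cdot2^{-j}\Z^d$. So the cubes $3Q$ of one class are closures of cubes of a single grid. If two of them meet, they have equal size by Lemma~\ref{lem:trunc}\,(d). Hence these grid cubes are disjoint.

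Put $w_l:=\sum_{Q\in\cQ_l}b_Q$. Lemma~\ref{lem:basic}\,(c), applied to $w_1,\dots,w_s,w_0$ in this order, gives $\id+w=h_0h_s\cdots h_1$ with factors in $G_2$ such that
\[
 \mu(h_0)\leq Ct/A,\qquad\mu(h_l)\leq CA^{r-1}t\quad(1\leq l\leq s).
\]
For $l\geq1$, the map $h_l$ is supported in the union of the sets $\psi_l(2Q)$ with $Q\in\cQ_l$, where $\psi_l=\id+w_1+\dots+w_{l-1}$. By Lemma~\ref{lem:trunc}\,(b) and (d), $\psi_l$ moves the points of $2Q$ by at most $CA^{r-1}t\,\ell(Q)$. For small $t$, the set $\psi_l(2Q)$ thus lies in the interior of $3Q$.

If $\ve$ is small in terms of $A$, then Lemma~\ref{lem:trunc}\,(c) allows us to apply Proposition~\ref{prop:disperse} to $h_1,\dots,h_s$, with $A^{-r}$ in place of $\eta$. This moves $h_l$ to some $h_l'\in G_3$ with $\mu(h_l')\leq Ct/A$. Then $F':=h_0h_s'\cdots h_1'$ satisfies $\mu(F')\leq Ct/A$. Choose first $A$ and then $\ve$.
\end{proof}

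\section{Commutators for the product foliation}\label{sec:local}

\begin{setup}\label{setup:sigma}
Let $x_*:=(8,0,\dots,0)\in\R^n$ and $\sigma(x):=(x+x_*)/2$, so that $\sigma(W_1)\subseteq W_5$. Put
\[
 D:=[-20,7]\times[-7,7]^{n-1}\times[-2,2]^m .
\]
On $\sigma^k(D)$ we have $2^{-k}\leq8-x_1\leq28\cdot2^{-k}$. Hence $\sigma^k(D)$ and $\sigma^l(D)$ are disjoint if $|k-l|\geq5$.

Fix a smooth vector field which is tangent to the leaves, is supported in $D$, and equals $-13\,\partial_{x_1}$ on $[-19,6]\times[-6,6]^{n-1}\times T$. Let $(\tau_s)_{s\in\R}$ be its flow. Then $\tau_1(W_6\times\R^m)$ is disjoint from $W_6\times T$.
\end{setup}

The results of the preceding sections combine as follows.

\begin{prop}[Norm reduction]\label{prop:reduce}
Let $\eta>0$. Every $f\in G_1$ with $\mu(f)\leq t$ can be moved to a diffeomorphism $\sigma\tilde f\sigma^{-1}$, where $\tilde f\in G_1$ and $\mu(\tilde f)\leq\eta t$.
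\end{prop}

\begin{proof}
Put $\eta':=\eta/(4\cdot3^r)$. Take $K$ from Proposition~\ref{prop:low} for $\eta'$, then $\ve$ from Proposition~\ref{prop:L2} for $\eta'/(C_1K)$, and then $\rho$ from Proposition~\ref{prop:high} for $\ve$.

Proposition~\ref{prop:low} moves $f$ to $f'f''$. Proposition~\ref{prop:high}, with $Kt$ in place of $t$, moves $f''$ to some $F\in G_3$ with $\mu(F)\leq C_1Kt$ and $\nu(F)\leq\ve Kt$. Proposition~\ref{prop:L2}, with $C_1Kt$ in place of $t$, moves $F$ to some $F'\in G_3$ with $\mu(F')\leq\eta't$. Thus $f$ has been moved to $f'F'\in G_3$, and $\mu(f'F')\leq4\eta't$. Conjugation by $x\mapsto x/3$ yields $\tilde f$. Finally, conjugate by $\sigma$.
\end{proof}

We want to carry out infinitely many such reductions simultaneously, on the sets $\sigma^k(D)$. The rescaled conjugating maps do not fit together to a $C^r$-diffeomorphism, so we first replace them with maps close to the identity.

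\begin{lem}\label{lem:roots}
Let $B\geq1$, and let $t>0$ be small in terms of $B$. If $f'$ arises from $f$ by a $(B,t)$-move, then $f'f^{-1}$ is a product of four commutators whose entries lie in $G$, are supported in $D$ and satisfy $\mu\leq C(B)\sqrt t$.
\end{lem}

\begin{proof}
Let $g,h,h_\pm$ be as in Definition~\ref{defn:move}. By \ref{setup:sigma}, the maps $\tau_1g^{-1}\tau_{-1}$ and $h$ have disjoint supports. Hence $ghg^{-1}$ is obtained by conjugating $h$ first by $\tau_{-1}$ and then by $g\tau_1g^{-1}$. These are the time-one maps of the flows $\alpha_s=\tau_{-s}$ and $\alpha_s=g\tau_sg^{-1}$. In both cases $\alpha_s$ is supported in $D$. For $|s|\leq1$ it is $C(B)$-bounded, and $\mu(\alpha_s)\leq C(B)|s|$ by Lemma~\ref{lem:basic}\,(d).

Consider either flow, and any $h_0\in G$ with support in $D$ and $\mu(h_0)\leq C(B)t$. Put
\[
 L:=\lceil t^{-1/2}\rceil,\qquad a:=\alpha_{1/L},\qquad h_j:=a^jh_0a^{-j},\qquad b:=h_{L-1}\cdots h_1h_0 .
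\]
Since $a^j=\alpha_{j/L}$, Lemma~\ref{lem:basic} gives $\mu(h_j)\leq C(B)t$ for $0\leq j\leq L$, and $\mu(a),\mu(b)\leq C(B)\sqrt t$. From $h_Lb=(aba^{-1})h_0$ we obtain
\[
 (\alpha_1h_0\alpha_1^{-1})\,h_0^{-1}=[a,b]\,[b,h_0].
\]
Using this for both flows, we write $(ghg^{-1})h^{-1}$ as a product of four commutators of the required kind. Finally, $f'f^{-1}$ is its conjugate by $h_+$. By Lemma~\ref{lem:basic}\,(a) and (b), conjugating the entries by $h_+$ preserves a bound of the form $C(B)\sqrt t$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Apply Proposition~\ref{prop:reduce} with $\eta:=4^{-(r+1)}$. The associated number $B$ depends only on $n,m,r$. Let $t:=\mu(f)>0$ be small and $f_0:=f$. Iterating the proposition and using Lemma~\ref{lem:roots}, we obtain $f_k\in G_1$ with $\mu(f_k)\leq\eta^kt$ and
\begin{equation}\label{eq:step}
 f_k=\Big(\prod_{i=1}^{4B}[a_{k,i},b_{k,i}]\Big)\,\sigma f_{k+1}\sigma^{-1}\qquad(k\geq0),
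\end{equation}
where some commutators may be trivial. The maps $f_k$, $\sigma f_{k+1}\sigma^{-1}$, $a_{k,i}$ and $b_{k,i}$ are supported in $D$ and satisfy
\begin{equation}\label{eq:decay}
 \mu\leq C\,2^{-(r+1)k}\sqrt t .
\end{equation}

Let $(h_k)_{k\geq0}$ be any sequence in $G$ with supports in $D$, and let $j\geq0$. Define a bijection $\Pi_j(h_k)$ of $\R^d$ to be $\sigma^kh_k\sigma^{-k}$ on $\sigma^k(D)$ for $k=j,j+5,j+10,\dots$, and the identity elsewhere. These sets are disjoint, so $\Pi_j$ respects termwise products. Suppose that the sequence satisfies \eqref{eq:decay}. Then $\mu(\sigma^kh_k\sigma^{-k})\leq C2^{-k}\sqrt t$ by \eqref{eq:scale}. The series of the maps $\sigma^kh_k\sigma^{-k}-\id$ therefore converges in the $C^r$-norm, and $\mu(\Pi_j(h_k))\leq C\sqrt t$. For small $t$, Lemma~\ref{lem:basic}\,(a) shows that $\Pi_j(h_k)\in G$. Its support lies in $[-20,20]^d$.

Put $F_j:=\Pi_j(f_k)$. As $\Pi_j(\sigma f_{k+1}\sigma^{-1})=F_{j+1}$, applying $\Pi_j$ to \eqref{eq:step} gives
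\[
 F_jF_{j+1}^{-1}=\prod_{i=1}^{4B}\big[\Pi_j(a_{k,i}),\Pi_j(b_{k,i})\big].
\]
On the other hand, $F_0=fF_5$. Hence $f=(F_0F_1^{-1})\cdots(F_4F_5^{-1})$ is a product of $20B$ commutators with the asserted properties.
\end{proof}

\section{Foliated manifolds and fibre bundles}\label{sec:global}

The passage to manifolds is the usual fragmentation argument (cf.\ \cite{Ry,Ts}). We include it to show that charts of class $C^r$ suffice.

\begin{proof}[Proof of Theorem A]
Let $(f_s)$ be a leaf-preserving isotopy with support in a compact set $K$. Choose foliation charts $\varphi_i\colon U_i\to\R^n\times\R^m$, $1\leq i\leq k$, which are onto and for which the sets $V_i:=\varphi_i^{-1}((-\frac12,\frac12)^d)$ cover $K$. The $C^r$-diffeomorphisms supported in $\bigcup_i\varphi_i^{-1}([-1,1]^d)$ form a topological group. After subdividing $[0,1]$, we may thus assume that all $f_s$ lie in a prescribed identity neighbourhood.

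In the chart $\varphi_1$, the map $f_s$ then has the form $\id+u_s$ on $[-2,2]^d$, with $u_s$ small in the $C^r$-norm. Here $u_s$ takes its values in $\R^n$. Indeed, a leaf meets the chart in countably many plaques, so the transverse coordinate of each path $s\mapsto f_s(z)$ is constant. Let $\zeta$ be smooth, supported in $[-1,1]^d$ and equal to $1$ on $[-\frac12,\frac12]^d$. Extend $h^1_s:=\id+\zeta u_s$ to $M$ by the identity. Then $(h^1_s)^{-1}f_s$ is again a small leaf-preserving isotopy. It fixes $V_1$ pointwise, as well as every point fixed by $f_s$.

Repeating this in the other charts, we obtain $f_s=h^1_s\cdots h^k_s$. In the chart $\varphi_i$, the map $h^i_1$ satisfies the hypotheses of Theorem B, if the identity neighbourhood was small enough. So it is a product of commutators in $G$. Extension by the identity maps $G$ homomorphically into $\Diff^r_c(M,\cF)_0$, which completes the proof.
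\end{proof}

\begin{proof}[Proof of Theorem C]
(a) We use the following algebraic fact \cite[Theorem 2.2]{BIP}. If $H\subseteq G$ is a subgroup and $\psi\in G$ is such that the groups $\psi^iH\psi^{-i}$, $0\leq i\leq k$, commute with one another, then each product of $k$ commutators in $H$ is a product of two commutators in $G$.

By Theorem A, any $f\in G$ is a product of some number $k$ of commutators. Their entries generate a group $H$ supported in a compact set. A suitably cut off translation along the leaves provides $\psi\in G$ such that the images of this set under $\psi^0,\dots,\psi^k$ are disjoint.

(b) Let $\mathcal H$ be the group in question and $(f_s)$ be a path in $\mathcal H$ starting at $\id$. It covers an isotopy $(\bar f_s)$ of $X$. After subdividing $[0,1]$, the preceding proof gives $\bar f_s=\bar h^1_s\cdots\bar h^k_s$, where each isotopy $(\bar h^i_s)$ is compactly supported in a chart $U_i\cong\R^{\dim X}$. A trivialization of $\pi$ over $U_i$ defines a lifting homomorphism $\Diff^r_c(U_i)_0\to\mathcal H$. Its domain is perfect by Theorem A, applied to the foliation with one leaf. Hence the lifts $h^i_s$ lie in the commutator subgroup of $\mathcal H$. The isotopy $(h^1_s\cdots h^k_s)^{-1}f_s$ preserves every fibre. By Theorem A for the foliation by fibres, its endpoint is a product of commutators as well.
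\end{proof}

\end{document}
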